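# The value-oracle complexity of finite-valued CSPs

Claude

*Autonomous unpublished manuscript*

## Abstract

Thapper and Živný classified the finite-valued constraint languages whose instances can be minimised in polynomial time when given as explicit sums. They also asked whether tractability persists when the objective is given only by a value oracle. We show that it does not, and we determine when it does.

For every class defined by finitely many idempotent fractional polymorphisms, and for every finite core language, we prove an unconditional dichotomy. Either minimisation has a fully polynomial randomised additive approximation scheme, or it needs exponentially many queries. The criterion is decidable and involves only the binary functions of the class.

We also settle the two best-known special cases. Minimising a $k$-submodular function needs $2^{\Omega(n)}$ queries for every $k\ge3$. Submodular functions on products of arbitrary finite lattices can be minimised exactly in deterministic polynomial time.

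## 1. Introduction

### Previous results

Let $D$ be a finite set. A function $f:D^n\to\mathbb R$ *admits* a probability distribution $\omega$ on operations $D^m\to D$ as a *fractional polymorphism* if
$$\mathbb E_{g\sim\omega}\,f(g(x^1,\dots,x^m))\le \tfrac1m\textstyle\sum_j f(x^j)\qquad\text{for all }x^1,\dots,x^m\in D^n .$$
Thapper and Živný [22] proved that explicit sums of functions from a finite-valued language can be minimised by linear programming if the language admits a binary symmetric fractional polymorphism. Otherwise the problem is NP-hard.

The prototype of the tractable case is submodularity, where much more is true: a value oracle for $f$ suffices [10]. Whether this holds for all the tractable classes was asked in [21, §7]; see also [15]. The best known results are as follows.

* **Lattices.** Polynomial oracle algorithms are known for submodular functions on products of distributive lattices [10], for the pentagon and certain lattice constructions [17], and for diamonds [8]. The last result improved a pseudo-polynomial algorithm [18]. The case of an arbitrary finite lattice, raised in [5], was open even for modular lattices.
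* **Stars and trees.** Polynomial oracle algorithms are known for bisubmodular functions [19], skew bisubmodular functions [9, 13], and strongly tree-submodular functions on binary trees [16]. The $k$-submodular case with $k\ge3$ was open [11, 12, 16].
* **General fractional polymorphisms.** Brown-Cohen and Raghavendra [2] achieved additive error $\varepsilon\|f\|_\infty$ with $\mathrm{poly}(n,1/\varepsilon)$ queries when the fractional polymorphism is measure preserving and transitive symmetric.

We know of no earlier classification in the oracle model. Nor do we know of an earlier superpolynomial query lower bound for a finite-valued class that is tractable in the explicit model.

### New results

A **class** $\mathcal C$ on $D$ is a sequence of rational polyhedral cones $\mathcal C_n\subseteq\mathbb R^{D^n}$ that contain the constant functions and are closed under:

* substituting variables or elements of $D$ for arguments, and adding dummy variables;
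* minimising over a variable.

Call $\omega$ *idempotent* if every operation in its support satisfies $g(a,\dots,a)=a$. The functions admitting a given finite set of idempotent fractional polymorphisms with rational weights form a class. This covers the families above. So does the expressive power of a finite language with constants (Section 5).

Fix an inclusion-minimal set $A\subseteq D$ on which every $u\in\mathcal C_1$ attains its minimum. In the standard examples $A=D$. A **switch** is an ordered pair $e=(s,t)$ of distinct elements of $A$ such that $\arg\min_A w=\{s,t\}$ for some $w\in\mathcal C_1$. Put
$$H_e=\{(h(\cdot,s),\,h(\cdot,t)):h\in\mathcal C_2\}.$$

> **Planting condition (P).** There are a switch $e$, a probability distribution $\mu$ on $D$, and pairs $(u,v_a)\in H_e$ for $a\in D$, with a common first component $u$, such that
> $$\sum_a\mu(a)v_a(b)\ge u(b)\ \text{ for all } b\in D,\qquad\text{and}\qquad \sum_a\mu(a)v_a(a)<\min u .$$

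Think of $a$ as a secret label of a variable. Moving the switch from $s$ to $t$ gives no gain on average, but it gives a gain to someone who knows the label. Given $\mathcal C_2$, condition (P) is an existential sentence over the reals, so it is decidable.

**Theorem 1 (dichotomy).** Fix a class $\mathcal C$. Consider the following task. Given $\varepsilon\in(0,\frac12)$, $M$, and a value oracle for an integer-valued $f\in\mathcal C_n$ with $|f|\le M$, find with probability at least $2/3$ a point $x$ with $f(x)\le\min f+\varepsilon M$.

* **(a)** If (P) fails, the task can be solved with $O(n^4\varepsilon^{-3}\log(1/\varepsilon))$ queries in time $\mathrm{poly}(n,1/\varepsilon,\log M)$. In particular, an exact minimiser can be found in randomised time $\mathrm{poly}(n,M)$.
* **(b)** If (P) holds, every randomised algorithm needs $2^{\Omega(n)}$ queries, even for $M=O(n)$ and a suitable constant $\varepsilon>0$.

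**Theorem 2.** For every $k\ge3$, minimising a $k$-submodular function of $n$ variables with success probability $2/3$ needs $\Omega(e^{n/72})$ value queries.

**Theorem 3.** Let $L_1,\dots,L_n$ be arbitrary finite lattices, given by their tables. Let $f:L_1\times\dots\times L_n\to\mathbb Z$ be submodular, with $|f|\le M$, and given by a value oracle. A minimiser of $f$ can be found deterministically in time polynomial in $\sum_i|L_i|$ and $\log M$.

Explicit sums of $k$-submodular functions are tractable [21], so Theorem 2 answers the question of Thapper and Živný negatively. Theorem 3 answers the lattice question positively.

We do not know whether exact minimisation in Theorem 1(a) can always be made polynomial in $\log M$. Languages that are neither cores nor closed under constants are not classified here.

**Borrowed ideas.** Hiding a random solution from polynomially many queries is a standard method in submodular maximisation [7, 14]. The analysis in Section 4.5 drags an optimal point along with the algorithm, as in [3, 14]. The outer descent is modelled on steepest descent for discrete convex functions, as in [16]. Theorem 3 follows the ellipsoid approach of [10]. The main new ingredients are condition (P) and the balancing Lemmas 8 and 11.

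## 2. Preliminaries

Write $\Delta(S)$ for the probability distributions on $S$, and $\delta_a$ for a point mass. For a distribution $\pi$, put $u(\pi)=\langle\pi,u\rangle=\sum_a\pi(a)u(a)$. The point $y[i\to a]$ is $y$ with coordinate $i$ replaced by $a$. The unary function $f_{y,i}(a)=f(y[i\to a])$ is a *slice* of $f$.

A function $\ell(x)=\ell_0+\sum_i\ell_i(x_i)$ is *separable*. For a tuple $\mu=(\mu_i)$ of distributions, put $\ell(\mu)=\ell_0+\sum_i\ell_i(\mu_i)$.

We use three simple facts.

1. Every $f\in\mathcal C_n$ attains its minimum on $A^n$. Indeed, slices lie in $\mathcal C_1$, so any point can be moved into $A^n$ one coordinate at a time without increasing $f$. This takes $O(n)$ queries.
2. By minimality of $A$, each $a\in A$ is the unique minimiser on $A$ of some $w_a\in\mathcal C_1$.
3. $H_e$ is a rational polyhedral cone containing $(u,u)$ for all $u\in\mathcal C_1$. It is closed under adding a separate constant to each component. To see this, add to $h(x,z)$ a constant and a nonnegative multiple of $w_s(z)$ or $w_t(z)$.

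If $|A|=1$ then minimisation is trivial and (P) fails, so assume $|A|\ge2$.

We use Motzkin's transposition theorem [20] in the following form.

**Duality.** Let $P$ be a rational polyhedral cone, and let $\alpha_j,\beta_k$ be finitely many rational linear forms. Suppose that $\max_j\alpha_j\ge0$ at every point of $P$ where all $\beta_k\ge0$. Then there are a rational probability vector $\kappa$ and rationals $\lambda_k\ge0$ such that $\sum_j\kappa_j\alpha_j\ge\sum_k\lambda_k\beta_k$ on $P$.

## 3. Lower bounds

### Proof of Theorem 1(b)

Add a small positive constant to every $v_a$, so that all inequalities in (P) become strict. Rational points are dense in a rational polyhedron, so we may take the data to be rational. After scaling, $u$ and the $v_a$ are integer-valued, and for some $\eta>0$
$$\sum_a\mu(a)v_a(b)\ge u(b)+\eta\quad(b\in D),\qquad \sum_a\mu(a)v_a(a)\le\min u-\eta .$$
For $X\in D^n$ define
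$$F_0(y)=\sum_iu(y_i),\qquad F_X(y)=\min\Big\{F_0(y),\ \sum_iv_{X_i}(y_i)\Big\}.$$

We first check that $F_X\in\mathcal C_n$. Let $h_a\in\mathcal C_2$ realise $(u,v_a)$, and let $w$ define the switch, with $\min w=0$. By Fact 1, for large $K$,
$$F_X(y)=\min_z\Big(Kw(z)+\sum_ih_{X_i}(y_i,z)\Big).$$
The values of $F_X$ are integers of size $O(n)$.

Draw $X_1,\dots,X_n$ independently from $\mu$. Hoeffding's inequality gives a constant $c>0$ such that
$$\Pr[F_X(y)\ne F_0(y)]\le e^{-cn}\ \text{ for each fixed } y,\qquad \Pr[F_X(X)>\min F_0-\eta n/2]\le e^{-cn}.$$

Fix the random bits of an algorithm that makes at most $q$ queries, and run it on $F_0$. With probability at least $1-(q+2)e^{-cn}$, the function $F_X$ agrees with $F_0$ at all the queries and at the output, and also $F_X(X)\le\min F_0-\eta n/2$. In that event the algorithm behaves identically on $F_X$, and its error is at least $\eta n/2$. Averaging over the random bits shows that $q=\Omega(e^{cn})$. ∎

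### Proof of Theorem 2

Here $D=\{0,1,\dots,k\}$. The commutative idempotent operations $\sqcap,\sqcup$ are given by $a\sqcap0=0$, $a\sqcup0=a$, and $a\sqcap b=a\sqcup b=0$ for distinct nonzero $a,b$. A function is $k$-submodular if $f(x)+f(y)\ge f(x\sqcap y)+f(x\sqcup y)$.

Let $|y|$ be the number of nonzero coordinates of $y$. For $X\in\{1,2,3\}^n$, let $S(y)=\{i:y_i=X_i\}$. Put
$$F_X(y)=|y|-2\varphi(S(y)),\qquad \varphi(S)=\max\{0,\ |S|-5n/12\}.$$

Suppose that $x$ and $y$ have distinct nonzero entries in exactly $m$ coordinates. Then
$$|x|+|y|-|x\sqcap y|-|x\sqcup y|=2m .$$
Moreover $S(x\sqcap y)=S(x)\cap S(y)$, and $S(x\sqcup y)$ arises from $S(x)\cup S(y)$ by deleting at most $m$ elements. Since $\varphi$ is a convex 1-Lipschitz function of cardinality,
$$\varphi(S(x))+\varphi(S(y))\le\varphi(S(x\sqcap y))+\varphi(S(x\sqcup y))+m .$$
So $F_X$ is $k$-submodular.

We have $F_X(X)=-n/6$. For uniform $X$ and fixed $y$, Hoeffding's inequality gives $F_X(y)=|y|\ge0$ except with probability $e^{-n/72}$. As above, $q$ queries give success probability at most $(q+1)e^{-n/72}$. ∎

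## 4. The algorithm: proof of Theorem 1(a)

We first reduce minimisation to competing with the best point of an exponentially large neighbourhood. We then construct random separable functions that bound $f$ from below, in expectation, on that neighbourhood. The failure of (P) is used only in Lemma 7.

### 4.1 Neighbours

For a switch $e=(s,t)$ and $a,b\in D$, write $a\sqsubseteq_e b$ if one of the following holds:

* $a=b$;
* $(a,b)=(s,t)$;
* some $(u,v)\in H_e$ has $\arg\min_Au=\{a\}$ and $\arg\min_Av=\{b\}$.

We do not need this relation to be an order. Extend it coordinatewise to tuples. Call $x\in A^n$ a *neighbour* of $c\in A^n$ if $c\sqsubseteq_e x$ for some switch $e$.

**Lemma 4.** Let $f\in\mathcal C_n$ and $x,y\in D^n$. If $y_j\sqsubseteq_e x_j$ for all $j\ne i$, then $(f_{y,i},f_{x,i})\in H_e$.

*Proof.* We build a binary function $h(a,z)$ from $f$. Put $a$ in coordinate $i$, and treat each coordinate $j\ne i$ as follows.

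* If $y_j=x_j$, substitute this constant.
* If $(y_j,x_j)=(s,t)$, substitute $z$.
* Otherwise substitute a new variable $z_j$ and add $Kh_j(z_j,z)$, where $h_j\in\mathcal C_2$ witnesses $y_j\sqsubseteq_e x_j$.

Minimise over the new variables. By Fact 1 they may be restricted to $A$. For large $K$ they take the values $y_j$ when $z=s$, and the values $x_j$ when $z=t$. So $h(\cdot,s)=f_{y,i}$ and $h(\cdot,t)=f_{x,i}$ up to additive constants. Fact 3 finishes the proof. ∎

### 4.2 Some neighbour closes a constant fraction of the gap

**Lemma 5.** There is a constant $K=K(\mathcal C)\ge1$ such that, for all $n$ and all $f\in\mathcal C_n$, every $c\in A^n$ has a neighbour $x$ with
$$f(c)-f(x)\ge (f(c)-\min f)/K .$$

*Proof.* We first show that if $c\in A^m$ does not minimise $g\in\mathcal C_m$, then some neighbour of $c$ is strictly better.

Let $V$ be the span of $\mathcal C_m$, and regard the points of $A^m$ as evaluation functionals on $V$. The dual cone $\mathcal C_m^*\subseteq V^*$ is pointed. Consider the polyhedron
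$$Q=\operatorname{conv}(A^m)+\mathcal C_m^* .$$
The points of $A^m$ are distinct vertices of $Q$, because $x$ is exposed by the function $y\mapsto\sum_iw_{x_i}(y_i)$ plus a small relative interior point of $\mathcal C_m$. There are no other vertices.

Since $c$ is not optimal, $g$ decreases strictly along some edge of $Q$ at $c$. This edge is bounded because $g\ge0$ on $\mathcal C_m^*$. Let $x\in A^m$ be its other end. A linear form $g'$ exposing the edge is bounded below on $Q$. Hence $g'\in\mathcal C_m$, and $\arg\min_{A^m}g'=\{c,x\}$.

Choose $k$ with $c_k\ne x_k$. Minimising $g'$ over all other coordinates shows that $e=(c_k,x_k)$ is a switch. For $j\ne k$, minimising over all coordinates except $j$ and $k$ gives a binary function witnessing $c_j\sqsubseteq_e x_j$. So $x$ is a neighbour of $c$, as claimed.

By Duality, for all $c,x^*\in A^m$ there are therefore numbers $\lambda_x\ge0$ with
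$$g(x^*)-g(c)\ge\sum_{x\text{ a neighbour of }c}\lambda_x\,(g(x)-g(c))\qquad\text{for all }g\in\mathcal C_m. \tag{1}$$
Let $K\ge1$ bound $\sum_x\lambda_x$ over the finitely many choices of $c,x^*$ with $m\le|A|^2$.

Now take $f\in\mathcal C_n$, a point $c\in A^n$, and a minimiser $x^*\in A^n$. Identify the variables $i$ that have the same pair $(c_i,x_i^*)$. This gives a function in $\mathcal C_m$ with $m\le|A|^2$. Neighbours in $A^m$ lift to neighbours in $A^n$, and $c$ is its own neighbour. So (1) gives the lemma. ∎

### 4.3 Two inequalities for a single coordinate

Until Section 4.6, fix a switch $e$ and omit it from the notation.

**Lemma 6.** For every $a\in D$ and $b\in A$ there are a rational distribution $\kappa(a,b)$ on $\{a':b\sqsubseteq a'\}$ and a rational vector
$$\Lambda(a,b)=\sum_{d\in A}\lambda_d(\delta_d-\delta_b),\qquad\lambda_d\ge0,$$
such that
$$v(a)-v(\kappa(a,b))\ge\langle\Lambda(a,b),u\rangle\qquad\text{for all }(u,v)\in H .$$

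*Proof.* Suppose that $(u,v)\in H$ and that $b$ minimises $u$. For small $\eta>0$, any $a'\in\arg\min_A(v+\eta w_b)$ also minimises $v$. Add $\eta w_b+\eta'w_{a'}$ to both $u$ and $v$, with $\eta'>0$ much smaller than $\eta$. The resulting pair witnesses $b\sqsubseteq a'$.

Thus $\max_{a'\sqsupseteq b}(v(a)-v(a'))\ge0$ whenever $u(d)-u(b)\ge0$ for all $d\in A$. Apply Duality. ∎

**Lemma 7.** Suppose that (P) fails. For every rational $\mu\in\Delta(D)$ one can compute, in polynomial time, distributions $\pi\in\Delta(D)$ and $\rho\in\Delta(A)$ such that
$$\sum_a\mu(a)\big(v_a(a)-v_a(\pi)\big)\ge u(\rho)-u(\pi)$$
whenever $(u,v_a)\in H$ for all $a$.

*Proof.* Take such a tuple $(u,(v_a))$. Let $b\in D$ minimise $\sum_a\mu(a)v_a(b)-u(b)$, and let $m$ be the minimum value. The functions $v_a-m$ satisfy the first inequality of (P), so they violate the second. If $b'\in A$ minimises $u$, this says
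$$\sum_a\mu(a)\big(v_a(a)-v_a(b)\big)+u(b)-u(b')\ge0 .$$

By Duality, some convex combination of these linear forms, indexed by $(b,b')\in D\times A$, is nonnegative on the whole cone of tuples. Let $\pi$ and $\rho$ be its marginals. The combination is found by a linear program with one constraint for each generator of this fixed cone. ∎

### 4.4 Balanced schedules

Fix $c\in A$ and a rational $\mu\in\Delta(D)$. A *route* is a sequence $c=b_0,b_1,\dots,b_r$ in $A$ with $r\le|A|$. It defines a *shadow chain*, the Markov chain
$$a_0\sim\mu,\qquad a_j\sim\kappa(a_{j-1},b_j).$$
Put $\Lambda_j=\mathbb E\,\Lambda(a_{j-1},b_j)$. Attach to the route the pair $(\pi,\rho)$ that Lemma 7 gives for the law of $a_r$.

A *$T$-schedule* $S$ is a route together with integers $0\le\tau_1\le\dots\le\tau_r\le T$. For $0\le\tau\le T$ define the following vector in $\mathbb R^A$:
$$g_\tau(S)=\sum_{j:\tau_j=\tau}\Big(\Lambda_j+\frac{\tau}{T}(\delta_{b_j}-\delta_{b_{j-1}})\Big)+\mathbf 1_{\tau=T}\,(\rho-\delta_{b_r}).$$
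These vectors will be the coefficients of the error terms in Section 4.5.

**Lemma 8.** There is a distribution on $T$-schedules with
$$\sum_{\tau=0}^T\|\mathbb E\,g_\tau(S)\|_1\le 2|A|/T .$$
It can be computed in time polynomial in $T$ and the encoding length of $\mu$.

*Proof.* We first allow real times $0\le\theta_1\le\dots\le\theta_r\le1$. Such timed routes $S$ form a compact metric space, namely a finite union of simplices. For a continuous map $U:[0,1]\to\mathbb R^A$ put
$$\Phi(S,U)=\sum_j\big\langle\Lambda_j+\theta_j(\delta_{b_j}-\delta_{b_{j-1}}),\,U(\theta_j)\big\rangle+\big\langle\rho-\delta_{b_r},\,U(1)\big\rangle .$$
This is continuous in $S$ and linear in $U$.

*For every $U$ there is an $S$ with $\Phi(S,U)\ge0$.* Let $\theta_1=0$, and let $b_1$ minimise $U(0)$. Given $b_j$, let $\theta$ be the last time at which $b_j$ minimises $U(\theta)$. If $\theta=1$, stop. Otherwise put $\theta_{j+1}=\theta$, and choose $b_{j+1}$ to be a minimiser along a sequence of times decreasing strictly to $\theta$. By continuity, both $b_j$ and $b_{j+1}$ minimise $U(\theta_{j+1})$.

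The last times of $b_1,b_2,\dots$ increase strictly. So these elements are distinct and $r\le|A|$. Every term of $\Phi(S,U)$ is now nonnegative:

* $\langle\Lambda_j,U(\theta_j)\rangle\ge0$, because $b_j$ minimises $U(\theta_j)$.
* $\theta_j\langle\delta_{b_j}-\delta_{b_{j-1}},U(\theta_j)\rangle=0$, because $\theta_1=0$ and all later steps occur at ties.
* The last term is nonnegative, because $b_r$ minimises $U(1)$.

*Balancing.* For any $U_1,\dots,U_m$, the compact convex hull of the vectors $(\Phi(S,U_k))_{k\le m}$ contains $0$. Otherwise a separating hyperplane would give a linear combination $U$ of the $U_k$ with $\Phi(S,U)<0$ for all $S$. By weak compactness, a single probability measure on timed routes satisfies $\mathbb E\,\Phi(S,U)=0$ for every continuous $U$.

The functional $U\mapsto\mathbb E\,\Phi(S,U)$ is integration against a finite $\mathbb R^A$-valued measure on $[0,1]$. That measure is therefore zero. In particular it vanishes on each cell $[\tau/T,(\tau+1)/T)\cap[0,1]$.

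Put $\tau_j=\lfloor T\theta_j\rfloor$. Then $\mathbb E\,g_\tau$ differs from the measure of cell $\tau$ only in that the coefficients $\theta_j$ are replaced by $\tau_j/T$. The total change in $\ell_1$-norm is at most $2|A|/T$. This proves existence.

There are $O(T^{|A|})$ schedules, so linear programming finds such a distribution. ∎

### 4.5 A random separable lower bound

Let $f\in\mathcal C_n$ take values in $[0,1]$. Let $c\in A^n$, and let $\mu=(\mu_i)$ be a tuple of rational distributions.

**Procedure Sweep$(c,\mu,T)$.**

1. Independently for each $i$, draw a schedule $S_i$ from Lemma 8 for $(c_i,\mu_i)$. Set $y=c$.
2. Perform rounds $\tau=0,\dots,T$. In each round, treat $i=1,\dots,n$ in turn:
   * Query the slice $u_{\tau,i}=f_{y,i}$.
   * For each step $j$ of $S_i$ with $\tau_j=\tau$, in order, set $y_i=b_j$.
   * If $\tau=T$, then replace $y_i$ by a fresh sample from the distribution $\pi$ attached to $S_i$.

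Let $y^\tau$ be the point after round $\tau$, and let $y^{-1}=c$. For $u\in\mathcal C_1$ with values in $[0,1]$, define
$$\psi(a,\pi,u)=\min\{v(a)-v(\pi):(u,v)\in H,\ v\in[0,1]^D\}.$$
This linear program is feasible, with $v=u$, and its value lies in $[-1,1]$.

The procedure returns the separable function $\ell(x)=f(y^T)+\sum_i\ell_i(x_i)$, where
$$\ell_i(a)=\mathbb E\Big[\sum_j\langle\Lambda(a_{j-1},b_j),u_{\tau_j,i}\rangle+\psi(a_r,\pi,u_{T,i})\Big].$$
Here the expectation is only over the shadow chain of $S_i$, started at $a_0=a$. The numbers $\ell_i(a)$ are computable in polynomial time and are bounded by a constant depending only on $\mathcal C$.

**Lemma 9.**

* **(i)** $\mathbb E\,\ell(x)\le f(x)$ for every $x\sqsupseteq c$.
* **(ii)** $\displaystyle\mathbb E\,\ell(\mu)\ge\mathbb E\,\frac1T\sum_{\tau=0}^{T-1}f(y^\tau)-\frac{2|A|n}{T}$.

*Proof.* (i) For the analysis, move a second point $X$ along with $y$, starting from $X=x$. When $y_i$ is set to $b_j$, replace $X_i$ by a fresh sample from $\kappa(X_i,b_j)$. When $y_i$ receives its final value, give $X_i$ that same value.

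Then $y\sqsubseteq X$ holds throughout, and $X=y^T$ at the end. During the turn of coordinate $i$ in round $\tau$, the slices $u=u_{\tau,i}$ and $v=f_{X,i}$ do not change. By Lemma 4, $(u,v)\in H$.

Condition on the schedules and on the past. By Lemma 6, step $j$ decreases $f(X)$ in expectation by at least $\langle\Lambda(a_{j-1},b_j),u\rangle$. The final step decreases it in expectation by $v(a_r)-v(\pi)\ge\psi(a_r,\pi,u)$.

Given the schedules, the shadow chains are independent of all the slices $u_{\tau,i}$. Summing the expected decreases therefore gives
$$f(x)-\mathbb E f(y^T)\ge\sum_i\mathbb E\,\ell_i(x_i).$$

(ii) Apply Lemma 7 with each $v_a$ attaining $\psi(a,\pi,u_{T,i})$. This gives
$$\ell_i(\mu_i)\ge\sum_j\langle\Lambda_j,u_{\tau_j,i}\rangle+u_{T,i}(\rho)-u_{T,i}(\pi). \tag{2}$$
Summation by parts gives
$$f(y^T)-\frac1T\sum_{\tau=0}^{T-1}f(y^\tau)=\sum_i\sum_{\tau=0}^T\frac\tau T\big(u_{\tau,i}(y_i^\tau)-u_{\tau,i}(y_i^{\tau-1})\big). \tag{3}$$
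The bracket in (3) equals $\sum_{j:\tau_j=\tau}\langle\delta_{b_j}-\delta_{b_{j-1}},u_{\tau,i}\rangle$, plus $u_{T,i}(y^T_i)-u_{T,i}(b_r)$ when $\tau=T$. Also $\mathbb E\,u_{T,i}(y_i^T)=\mathbb E\,u_{T,i}(\pi)$.

Add (2), summed over $i$, to (3), and take expectations:
$$\mathbb E\Big[\ell(\mu)-\frac1T\sum_{\tau<T}f(y^\tau)\Big]\ge\sum_i\sum_\tau\mathbb E\,\langle g_\tau(S_i),u_{\tau,i}\rangle .$$
The slice $u_{\tau,i}$ depends only on the schedules and final samples of the other coordinates. It is therefore independent of $S_i$. Its values lie in $[0,1]$, so each term on the right is at least $-\|\mathbb E\,g_\tau(S_i)\|_1$. Lemma 8 finishes the proof. ∎

### 4.6 Completing the algorithm

Replace $f$ by $(f+M)/2M$, and let $\eta>0$.

**Competing with a neighbourhood.** Fix $c\in A^n$ and a switch $e$. Run Sweep $R$ times, with inputs $\mu^1,\dots,\mu^R$ and outputs $\ell^1,\dots,\ell^R$. For each $i$, choose $\mu_i^k$ by the multiplicative weights rule on the set $\{a:c_i\sqsubseteq_e a\}$, with losses $\ell_i^1,\dots,\ell_i^{k-1}$. The standard regret bound [1] holds for every sequence of bounded losses. Summed over $i$, it gives
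$$\frac1R\sum_k\ell^k(\mu^k)\le\frac1R\sum_k\ell^k(x)+O(n/\sqrt R)\qquad\text{for all }x\sqsupseteq_e c .$$

Let $z$ be the best point queried. Apply Lemma 9 to each run, conditionally on the earlier runs. For every $x\sqsupseteq_e c$ we obtain
$$\mathbb E f(z)\le f(x)+O(n/\sqrt R+n/T).$$
With $T=O(n/\eta)$ and $R=O(n^2/\eta^2)$, the error is at most $\eta$. The number of queries is $O(RTn)=O(n^4/\eta^3)$.

To keep encoding lengths polynomial, round the losses to multiples of $1/R$ before each update, and use rational update factors. This does not affect the regret bound. Sampling from rational distributions can be done with negligible error.

**Descent.** Given $c$, run this routine for every switch. Take the best point found and move it into $A^n$ by Fact 1, obtaining $c'$. By Lemma 5,
$$\mathbb E[f(c')-\min f\mid c]\le(1-1/K)(f(c)-\min f)+\eta .$$
After $\lceil K\ln(1/\eta)\rceil$ iterations from any starting point in $A^n$, the expected gap is at most $(K+1)\eta$. Take $\eta$ to be a sufficiently small constant multiple of $\varepsilon$, and apply Markov's inequality. This proves Theorem 1(a). ∎

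## 5. Finite languages

Let $\Gamma$ be a finite set of rational-valued functions. Let $\langle\Gamma\rangle$ consist of the functions $\min_zF(x,z)$, where $F$ is a constant plus a nonnegative real combination of functions of $\Gamma$ applied to the variables. Let $\Gamma_c$ be the closure of $\Gamma$ under fixing arguments. As in [22], $\Gamma$ is a *core* if its unary fractional polymorphisms are supported on bijections.

**Corollary 10.** $\langle\Gamma_c\rangle$ is a class. If $\Gamma$ is a core, then both parts of Theorem 1 hold for $\langle\Gamma\rangle$, with (P) evaluated in $\langle\Gamma_c\rangle$.

*Proof.* The closure properties are clear. Polyhedrality follows by the indicator construction of [4]. Given $f(x)=\min_zF(x,z)$, choose an optimal $z(x)$ for each $x$. Each auxiliary variable then defines a map $\phi:D^n\to D$. Identifying auxiliary variables with equal maps does not change $f$.

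So we may index the auxiliary variables by all such maps, and require that $z_\phi=\phi(x)$ be optimal for each $x$. This imposes finitely many rational linear inequalities on finitely many weights. The function $f$ depends linearly on those weights, so the cone is rational polyhedral.

Now let $\Gamma$ be a core. Let $G$ be the set of operations in the supports of its unary fractional polymorphisms. Each $g\in G$ preserves every function of $\Gamma$. Indeed, consider an orbit of tuples under the group generated by one such support. By the defining inequality, the minimisers of the function within this orbit are closed under the generators. They therefore form the whole orbit.

By [22, §2.4], a map $g:D\to D$ lies in $G$ if and only if it maps optimal solutions to optimal solutions in every instance. For each $g\notin G$, identifying variables in a counterexample gives an instance, with variables indexed by $D$, in which the identity is optimal and $g$ is not. The sum $J$ of these instances has exactly $G$ as its set of minimisers. Normalise it so that $\min J=0$.

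Write $f\in\langle\Gamma_c\rangle$ as $f(x)=F(x,\mathrm{id})$ with $F\in\langle\Gamma\rangle$. For large $K$,
$$f'(x):=\min_z\big(F(x,z)+KJ(z)\big)=\min_{g\in G}f(g^{-1}x).$$
Thus $f'\in\langle\Gamma\rangle$, and one query to $f'$ costs $|G|$ queries to $f$. An approximate minimiser of $f'$ yields an equally good one for $f$. Since also $\langle\Gamma\rangle\subseteq\langle\Gamma_c\rangle$, the two oracle problems are equivalent. ∎

## 6. All finite lattices: proof of Theorem 3

Recall that $f$ is submodular if $f(x)+f(y)\ge f(x\wedge y)+f(x\vee y)$. For lattices we can replace the approximate balance of Lemma 8 by an exact one. This section is independent of Section 4. We may discard one-element factors.

### 6.1 Balanced chains

Let $L$ be a finite lattice with bottom $0$ and top $1$, and let $\mu\in\Delta(L)$. For $p<q$ put
$$\gamma_{pq}=\mathbb E_{x\sim\mu}\,\delta_{(x\vee p)\wedge q}-\delta_p .$$
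This vector has total mass zero and is supported on the interval $[p,q]$.

Call a pair $a<b$ **$\theta$-balanced** if there is a unit flow $\phi\ge0$ from $a$ to $b$, in the acyclic digraph of all pairs $p<q$, such that
$$\sum_{p<q}\phi_{pq}\gamma_{pq}=\theta(\delta_b-\delta_a).$$

The next lemma is an analogue of the Harder–Narasimhan filtration. It needs neither modularity nor a rank function.

**Lemma 11.** There are a chain $0=a_0<\dots<a_r=1$ and numbers $1\ge\theta_1\ge\dots\ge\theta_r\ge0$ such that each pair $(a_{j-1},a_j)$ is $\theta_j$-balanced. For rational $\mu$, the chain, the numbers and the flows can be computed in polynomial time.

*Proof.* For a chain $\sigma$ from $0$ to $1$, put $m_\sigma=\delta_0+\sum\gamma_{pq}$, where the sum is over the consecutive pairs of $\sigma$.

**Claim.** There are a distribution $\nu\in\Delta(L)$ and a random chain $\sigma$ such that $\mathbb E\,m_\sigma=\nu$ and $\operatorname{supp}\nu\subseteq\sigma$ almost surely.

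*The claim implies existence.* Let $a_0<\dots<a_r$ list $\operatorname{supp}\nu\cup\{0,1\}$. The part of $\sigma$ between $a_{j-1}$ and $a_j$ is a random path, so it defines a unit flow $\phi^j$. The vector $Z_j=\sum\phi^j_{pq}\gamma_{pq}$ has mass zero and is supported on $[a_{j-1},a_j]$. Moreover
$$\delta_0+\sum_jZ_j=\nu .$$
An element outside $\{a_0,\dots,a_r\}$ lies in at most one of these intervals and has $\nu$-mass zero. Hence $Z_j=\theta_j(\delta_{a_j}-\delta_{a_{j-1}})$ for some $\theta_j$. The masses of $\nu$ on the chain are then $1-\theta_1,\ \theta_1-\theta_2,\ \dots,\ \theta_r$. They are nonnegative, as required.

*Proof of the claim.* We repeatedly insert random elements into a weighted chain. Let $\mathcal M$ be the set of nondecreasing right-continuous maps $c:\mathbb R\to L$ with $c(t)=0$ for $t<0$ and $c(t)=1$ for $t\ge1$. Put
$$\nu_c=\int_0^1\delta_{c(t)}\,dt,\qquad d(c,c')=\inf\{s\ge0:c(t-s)\le c'(t)\le c(t+s)\text{ for all }t\}.$$
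Then $d\le1$. If $c$ is constant on an interval, then $c'$ has the same value there, except within distance $d(c,c')$ of the ends. Therefore
$$\|\nu_c-\nu_{c'}\|_\infty\le2d(c,c'). \tag{4}$$

Fix $\varepsilon\in(0,1)$. For $x\in L$ define $T_x:\mathcal M\to\mathcal M$ by
$$\tilde c(t)=(x\vee c(t-\varepsilon))\wedge c(t),\qquad (T_xc)(t)=\tilde c((1+\varepsilon)t).$$
The lattice operations are monotone, and $c(t-\varepsilon)\le\tilde c(t)\le c(t)$. These two facts give, respectively,
$$d(T_xc,T_xc')\le\frac{d(c,c')}{1+\varepsilon},\qquad d(T_xc,T_{x'}c)\le\varepsilon . \tag{5}$$

Next, we have
$$(1+\varepsilon)\nu_{T_xc}=\nu_c+\varepsilon\delta_0+\int_{\mathbb R}(\delta_{\tilde c(t)}-\delta_{c(t-\varepsilon)})\,dt .$$
Let $s$ be uniform in $[0,\varepsilon)$, and let $\sigma(c,s)$ be the chain $\{c(s+k\varepsilon):k\in\mathbb Z\}$. Split the integral according to $t$ modulo $\varepsilon$, and average over $x\sim\mu$. This gives
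$$(1+\varepsilon)\,\mathbb E_x\nu_{T_xc}=\nu_c+\varepsilon\,\mathbb E_s\,m_{\sigma(c,s)}. \tag{6}$$
Note that $\sigma(c,s)$ contains every $z$ with $\nu_c(z)>\varepsilon$.

Fix $c_0\in\mathcal M$. Draw $x_1,x_2,\dots$ independently from $\mu$, and put $c_N=T_{x_1}\cdots T_{x_N}c_0$. By (5), $d(c_N,c_{N+1})\le(1+\varepsilon)^{-N}$. Also, $c_{N+1}$ has the law of $T_xc_N$ for a fresh sample $x$. So by (4) and (6), for $N=N(\varepsilon)$ large enough,
$$\|\mathbb E\,m_{\sigma(c_N,s)}-\mathbb E\,\nu_{c_N}\|_\infty\le\varepsilon .$$

By (4) and (5), changing $x_j$ changes $\nu_{c_N}(z)$ by at most $2\varepsilon(1+\varepsilon)^{1-j}$. The Efron–Stein inequality [6] bounds the variance by half the sum of the squares of these bounds. Hence $\operatorname{Var}\nu_{c_N}(z)=O(\varepsilon)$.

Let $\varepsilon\to0$ along a sequence for which both $\mathbb E\,\nu_{c_N}$ and the law of $\sigma(c_N,s)$ converge. The limits $\nu$ and $\sigma$ satisfy $\mathbb E\,m_\sigma=\nu$. If $\nu(z)>0$, Chebyshev's inequality gives $\Pr[\nu_{c_N}(z)>\varepsilon]\to1$. So $z\in\sigma$ almost surely. This proves the claim.

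*Computation.* For each $a<b$, the set $\Theta(a,b)$ of $\theta\in[0,1]$ for which the pair is $\theta$-balanced is a closed interval, possibly empty. Linear programming finds its endpoints.

Put $\beta(0)=1$. Along a linear extension of $L$, let $\beta(b)$ be the largest element of
$$\bigcup_{a<b}\big(\Theta(a,b)\cap[0,\beta(a)]\big),$$
or $-\infty$ if this set is empty. Then $\beta(b)$ is the largest possible last value of a nonincreasing balanced chain from $0$ to $b$. By the existence part, $\beta(1)\ge0$, and backtracking yields a chain. Every $\theta_j$ so obtained is $1$ or an endpoint of some $\Theta(a,b)$, so it has polynomial encoding length. Linear programming then gives the flows. ∎

### 6.2 A separation routine

**Lemma 12.** Let $f$ be submodular on $\prod_iL_i$, and let $\mu_i\in\Delta(L_i)$ be rational. In oracle-polynomial time one can find a separable function $\ell\le f$ and a point $y$ with $f(y)\le\ell(\mu)$.

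*Proof.* Apply Lemma 11 in each coordinate. Merge all the steps into one list in order of nonincreasing $\theta$, keeping the order within each coordinate. Performing the steps gives a chain $\mathbf 0=y^0<\dots<y^m=\mathbf 1$ in the product. Let step $k$ change coordinate $i_k$, with value $\theta^k$ and flow $\phi^k$. Query the slice $u_k=f_{y^{k-1},i_k}$, and define
$$\ell(x)=f(\mathbf 0)+\sum_k\sum_{p<q}\phi^k_{pq}\big(u_k((x_{i_k}\vee p)\wedge q)-u_k(p)\big).$$

To prove $\ell\le f$, fix $x$ and put $\Psi(y)=f(x\vee y)-f(y)$. Let $y=y^{k-1}$, $i=i_k$ and $p<q$. The points $x\vee y[i\to p]$ and $y[i\to q]$ have join $x\vee y[i\to q]$ and meet $y[i\to(x_i\vee p)\wedge q]$. So submodularity gives
$$\Psi(y[i\to p])-\Psi(y[i\to q])\ge u_k((x_i\vee p)\wedge q)-u_k(p).$$
Weighted by the unit flow $\phi^k$, the left sides sum to $\Psi(y^{k-1})-\Psi(y^k)$. Summing over $k$ gives
$$f(x)-f(\mathbf 0)=\Psi(\mathbf 0)-\Psi(\mathbf 1)\ge\ell(x)-f(\mathbf 0).$$

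Finally, put $\theta^0=1$ and $\theta^{m+1}=0$. Since every step is balanced,
$$\ell(\mu)=f(y^0)+\sum_{k=1}^m\theta^k\big(f(y^k)-f(y^{k-1})\big)=\sum_{k=0}^m(\theta^k-\theta^{k+1})f(y^k).$$
This is a convex combination of the values $f(y^k)$. Return the best $y^k$. ∎

### 6.3 The algorithm

Regard $P=\prod_i\Delta(L_i)$ as a full-dimensional polytope in $\mathbb R^N$, where $N=\sum_i(|L_i|-1)$. Let $x^*$ be a minimiser of $f$, viewed as a vertex of $P$. Put $\eta=1/(4M)$ and
$$B=(1-\eta)x^*+\eta P .$$
The volume of $B$ is at least $(\eta/N)^N$. Every separable $\ell\le f$ satisfies $\ell\le\min f+\frac12$ on $B$.

Run the central-cut ellipsoid method [10], starting from a ball containing $P$. If the centre $\mu$ lies outside $P$, cut with a violated constraint of $P$. Otherwise call Lemma 12, record $y$, and keep the halfspace $\{\mu':\ell(\mu')\le\ell(\mu)\}$. Stop if $\ell$ is constant.

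As long as no recorded point is optimal, integrality gives $\ell(\mu)\ge f(y)\ge\min f+1$. In that case $\ell$ is nonconstant and the cut retains $B$. After $\mathrm{poly}(N,\log M)$ steps, carried out with polynomial precision, the ellipsoid has smaller volume than $B$. So an optimal point must have been recorded by then. Output the best recorded point. This proves Theorem 3. ∎
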